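\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Q{\mathbf{Q}}\def\Z{\mathbf{Z}}\def\C{\mathbf{C}}\def\A{\mathbf{A}}
\def\F{\mathbf{F}}\def\G{\mathbf{G}}\def\HH{\mathbf{H}}\def\W{\mathbf{W}}
\def\VV{\mathbb{V}}\def\LL{\mathbb{L}}\def\TT{\mathbb{T}}
\def\cE{\mathcal{E}}\def\cS{\mathcal{S}}\def\cL{\mathcal{L}}\def\cA{\mathcal{A}}
\def\m{\mathfrak{m}}\def\p{\mathfrak{p}}
\def\GL{\mathrm{GL}}\def\GSp{\mathrm{GSp}}\def\Sp{\mathrm{Sp}}
\def\SO{\mathrm{SO}}\def\GU{\mathrm{GU}}
\def\Fr{\mathrm{Fr}}\def\cor{\mathrm{cor}}\def\diag{\mathrm{diag}}
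\def\std{\mathrm{std}}\def\cyc{\chi_{\mathrm{cyc}}}\def\Gal{\mathrm{Gal}}

\title{An Euler system for $\GU(2,2)$ and the degree 5 Galois representation of $\GSp_4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct an Euler system for the exterior square Galois representations in the ordinary cohomology of the $\GU(2,2)$ Shimura fourfold, in its orthogonal form. At the theta lift of an ordinary Siegel cusp form of genus 2 we prove a reciprocity law: the bottom class is an explicit multiple of the obstruction to deforming the class of a special cycle along the Hida family. It follows that the Euler system is non-zero, and that so is its projection to the degree 5 Galois representation of the Siegel form twisted by an imaginary quadratic character.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

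Euler systems are among the few known means of passing from automorphic $L$-functions to the arithmetic of Galois representations. Most of them are geometric counterparts of Rankin--Selberg integrals, in which an Eisenstein series is replaced by a Siegel unit. Their construction raises two problems. The first is to prove norm relations, and there are now general methods for it (\cite{LSZ}, \cite{Loe}, \cite{CFL}). The second is to show that the classes are not zero in Galois cohomology. This does not follow from the non-vanishing of an archimedean regulator, and it is usually obtained from a computation in syntomic cohomology, as Kings, Loeffler, and Zerbes \cite{KLZ} did for the Beilinson--Flach classes of \cite{LLZ}.

In \cite{CG}, Cauchi and Gutierrez Terradillos represented a twist of the degree 5 $L$-function of $\GSp_4$ by an integral on $\GU(2,2)$. They suggested that it should lead to an Euler system for the degree 5 Galois representation. Earlier, Cauchi \cite{Cau} had obtained trace compatible classes for $\GU(2,2)$ from the Eisenstein classes of Faltings. We know of no result showing that classes of this kind are non-zero, either for the degree 5 representation or for the exterior square. In this article we solve both problems above for the push-forwards of Siegel units from a product of two modular curves. The non-vanishing is proved without syntomic cohomology, by showing that one of the classes is the derivative of an algebraic cycle.

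Let us state the results. Let $\sigma$ be a cuspidal representation of $\mathrm{PGSp}_4(\A)$ generated by a holomorphic Siegel cusp form $\Phi$ of weight $k_1\geq k_2\geq 3$ and any level. Let $T>0$ be the index of a non-zero Fourier coefficient of $\Phi$, and let $\chi_E$ be the character of $E=\Q(\sqrt{-\det T})$. Fix an odd prime $p$ and an isomorphism $\overline{\Q}_p\simeq\C$. We assume the following.
\begin{itemize}
\item[(H1)] $\Phi$ is fixed by $\GSp_4(\Z_p)$, the matrix $T$ lies in $\GL_2(\Z_p)$, and $p$ splits in $E$.
\item[(H2)] $\sigma$ is Siegel ordinary at $p$. That is, its spin Satake parameters $\alpha_1,\alpha_2,\alpha_3=\alpha_2^{-1},\alpha_4=\alpha_1^{-1}$ can be ordered so that $p^{(k_1+k_2-3)/2}\alpha_i$ is a unit for $i=1$ and has positive valuation for $i\neq1$.
\item[(H3)] The standard transfer $\tau$ of $\sigma$ to $\GL_5$ is cuspidal, and its Galois representation $\rho_\std:G_\Q\to\SO_5(\overline{\Q}_p)$ is irreducible.
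\end{itemize}
Put $V=\rho_\std\otimes\chi_E$. We work with the quasi-split group $\G=\SO(4,2)$ attached to $E$. Its adjoint group is $\mathrm{PGU}_{2,2}$, and the standard representation of ${}^L\G$ is the twisted exterior square.

Write $\Q(\ell)$ for the maximal $p$-extension of $\Q$ in $\Q(\mu_\ell)$, write $\Q(m)$ for the compositum of the $\Q(\ell)$ with $\ell\mid m$, and let $\Q_j$ be the layers of the cyclotomic $\Z_p$-extension $\Q_\infty$. Fix an integer $c>1$ prime to $6p$ with $c^{p-1}\not\equiv1\bmod p^2$. We call an integer $r\geq0$ \emph{classical} if $p-1$ divides it. Theorem \ref{ES} and Proposition \ref{family} give the following.

\begin{theorem}\label{main1}
There are a finite extension $L/\Q_p$, a finite set of primes $\Sigma$, a closed disc about $r=0$ with affinoid $L$-algebra $\cA$, and a representation $\W$ of $G_\Q$, free of rank $6$ over $\cA$ and cut out of the ordinary cohomology of $\G$, with the following properties.
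\begin{enumerate}
\item The fibre at $0$ is $W_0=V\oplus Lt$, where $t\neq0$ is the Galois invariant class of a special cycle. For almost all classical $r$ in the disc, $W_r$ is absolutely irreducible and is the exterior square Galois representation of an automorphic representation of $\G(\A)$.
\item Siegel units give classes $z_F\in H^1(F,\W)$ for $F=\Q(m)\Q_j$, where $m$ is a square-free product of primes $\ell\equiv1\bmod p$ outside $\Sigma$. They come from a bounded submodule of $\W$ independent of $F$, are compatible under corestriction in $j$, and satisfy
\[\cor_{F\Q(\ell)/F}\,z_{F\Q(\ell)}=P_\ell(\ell^{-1}\Fr_\ell^{-1})\,z_F\quad(\ell\nmid m),\qquad P_\ell(X)=\det(1-X\Fr_\ell\mid\W).\]
\end{enumerate}
\end{theorem}

Thus $(z_F)$ specializes at each $r$ to an Euler system $(z_F(r))$ in the sense of \cite{Rub}. Let $\beta(t)\in H^1(\Q,W_0)$ be the image of $t$ under the connecting map of
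\[0\longrightarrow W_0\xrightarrow{\ r\ }\W/r^2\W\longrightarrow W_0\longrightarrow0.\]
Our main result, proved in \S\ref{sec:rec}, is the following reciprocity law.

\begin{theorem}\label{main2}
We have
\[z_\Q(0)=\pm\,c^2\left(1-\tfrac1p\right)^2\log_p(c)\cdot\beta(t).\]
This class lies in $H^1(\Q,V)$, and its image under the dual exponential map at $p$ is non-zero.
\end{theorem}

\begin{corollary}\label{main3}\leavevmode
\begin{enumerate}
\item The projection of $(z_{\Q_j}(0))_j$ to $H^1_{\mathrm{Iw}}(\Q_\infty,V)$ is not torsion.
\item If $k_1=k_2=3$, then for infinitely many odd Dirichlet characters $\psi$ of $p$-power conductor there is a higher Chow cycle on a Shimura fourfold for $\G$ with non-zero \'etale regulator in $H^1(\Q,V(1)\otimes\psi)$.
\item For almost all classical $r$ in the disc, $(z_{\Q_j}(r))_j$ is not torsion. If moreover $\rho_\std$ has Zariski dense image in $\SO_5$, then for almost all such $r$ the dual of the strict Selmer group of $W_r^*(1)$ over $\Q_\infty$ is torsion, and its characteristic ideal divides the index of this class up to a power of $p$.
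\end{enumerate}
\end{corollary}

The idea behind Theorem \ref{main2} is that $z_\Q$ lies at the pole of the Eisenstein measure. There the twisted Siegel units collapse to the class of a congruence covering, a version of Mazur's Shimura covering (Proposition \ref{shimura}). The same class measures the failure of the special cycle to deform with the weight. The cycle cannot deform, because the two Hodge--Tate weights of $W_0$ equal to $0$ become $\pm r$. For $\GL_2\times\GL_2$, related phenomena at the pole of Hida's $p$-adic $L$-function are studied in \cite{RR} by means of \cite{KLZ}. Reducible points of Hida families are also used in \cite{LZ2}. Euler systems for exterior square motives have been announced by Cauchi, Graham, and Shah. We have not seen that work, and it may overlap with \S\ref{sec:ES}.

Two limitations should be stated. On $V$, the polynomial $P_\ell(X)$ is the Euler factor of $V$ multiplied by $1-X$. The same extra factor occurs for the symmetric square in \cite{LZ1}. We do not remove it, and we claim no bound for Selmer groups of $V$ itself. Also, Theorem \ref{main2} is a reciprocity law at one point, and we do not compare the classes with a $p$-adic $L$-function. Through Theorem \ref{AZ}, our results rely on Arthur's classification \cite{Art}.

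\section{Groups and Galois representations}

\subsection{Groups}

\subsubsection{Definitions}
Let $\VV_0=M_2(\Q)$ with the quadratic form $\det$, and let $\VV_T$ be the plane with a basis $x=(x_1,x_2)$ of Gram matrix $T$. Put $\VV=\VV_0\oplus\VV_T$, let $\LL=M_2(\Z)\oplus\Z x_1\oplus\Z x_2$, and set
\[\G=\SO(\VV),\qquad \HH=\{(h_1,h_2)\in\GL_2\times\GL_2:\det h_1=\det h_2\}.\]
The action $y\mapsto h_1yh_2^{-1}$ on $\VV_0$ defines $\iota:\HH\to\G$. Its kernel is $\G_m$ and its image is the stabilizer $\SO(\VV_0)$ of $x$. At neat levels it induces finite morphisms of Shimura varieties $Y_\HH\to Y_\G$ over $\Q$, of dimensions $2$ and $4$.

Let $\Sigma$ be a finite set of primes containing those which divide $6pc$ and those at which $\sigma$ is ramified or $\LL$ is not self-dual. Outside $\Sigma$ we use the stabilizer $K^\Sigma$ of $\LL$ as level. At the primes of $\Sigma-\{p\}$ we fix a neat level $K_\Sigma$ for $\G$, and a neat level $C_\Sigma\subset\prod\HH(\Z_\ell)$ with $\iota(C_\Sigma)\subset K_\Sigma$. These data are arbitrary until \S\ref{sec:theta}.

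\subsubsection{Parabolic groups}
By (H1), there is an anti-isometry $\jmath$ from $\Z_px_1\oplus\Z_px_2$ onto the diagonal matrices of $M_2(\Z_p)$. Its graph $N$ is an isotropic plane in $\LL_p$, and $N^\perp/N$ has as basis the elementary matrices $e_{12},e_{21}$. Let $Q\subset\G_{/\Z_p}$ be the stabilizer of $N$, with unipotent radical $N_Q$. Let $\lambda$ be the character of $Q$ on $\wedge^3(N\oplus\Z_pe_{12})$, which is the weight $(1,1,1)$. For $n\geq1$ put
\[K_n=\{g\in\G(\Z_p):g\bmod p^n\in Q\},\qquad C_n=\HH(\Z_p)\cap\iota^{-1}(K_n),\]
and let $\HH(p^n)$ be the principal congruence subgroup. Write $Y_n=Y_\G(K^\Sigma K_\Sigma K_n)$.

\begin{lemma}\label{orbit}
The group scheme $\iota^{-1}(Q)$ is the torus $\{(\diag(a,d),\diag(a,d))\}$. It acts trivially on $N$, and $\lambda$ restricts to $a/d$ on it. The group $\HH(p^n)$ acts transitively on $K_n/K_{n+1}$.
\end{lemma}

\begin{proof}
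Since $\iota(h)$ fixes $\VV_T$, it preserves the graph of $\jmath$ exactly when it fixes every diagonal matrix. This gives the first two assertions. As $\dim\HH-2=5=\dim\G/Q$, the orbit map $\HH\to\G/Q$ is smooth over $\Z_p$, which gives the third.
\end{proof}

\subsection{Cohomology and Galois representations}

\subsubsection{Euler factors}\label{sec:P}
For $\ell\notin\Sigma$, let $P_\ell(X)$ be the polynomial over the spherical Hecke algebra of $\G(\Q_\ell)$ with Satake transform $\det(1-X\,\std(\cdot))$. Its coefficients take values in $\Z[1/\ell]$, because the half sum of the positive roots is integral. They are invariant under $g\mapsto g^{-1}$, and $X^6P_\ell(X^{-1})=\pm P_\ell(X)$. If $\ell$ is inert in $E$, then $1-X^2$ divides $P_\ell(X)$. Let $\TT$ be the algebra generated by all these coefficients.

\subsubsection{Ordinary cohomology}\label{sec:ord}
For $r\geq0$, let $\cE_r$ be the dual of the representation of $\G$ of highest weight $(k_1-3+r,k_2-3+r,r)$. Fix a $\G_{/\Z_p}$-stable lattice in $\cE_0$, and let $S$ be its image in the $N_Q$-coinvariants of $\cE_0$. The group $Q$ acts on $S$ through $\GL(N)$, and the coinvariants of $\cE_r$ are $S[1/p]\otimes\lambda^{-r}$.

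Let $\Lambda=\Z_p[[1+p\Z_p]]$, and let $[\,\cdot\,]:\Z_p^\times\to\Lambda^\times$ be the tautological character, trivial on $\mu_{p-1}$. For classical $r$, let $\p_r$ be the kernel of $[a]\mapsto a^r$. For a finite $\Lambda$-module $R$ and large $n$, the $K_n$-module $\cS_R=S\otimes R([\lambda]^{-1})$ defines a local system on $Y_n$.

Let $\varpi\in\G(\Q_p)$ act by $p$ on $N$, by $p^{-1}$ on the graph $\overline N$ of $-\jmath$, and trivially on $e_{12},e_{21}$. Let $U=[K_n\varpi K_n]$, with $\varpi$ acting trivially on $\cS_R$, and let $e=\lim U^{k!}$. By the Hochschild--Serre spectral sequence, $e$ is also defined on \'etale cohomology over number fields. We use the following standard facts of Hida theory (\cite{Hid}, \cite{TU}; see \cite[\S2]{LRZ} for general groups, in dual form). The groups
\[H^i(R)=eH^i(Y_{n,\overline\Q},\cS_R(2))\]
are independent of $n$ under pull-back. Extend $H^i$ to finitely generated $R$ by inverse limits. Then $M^i=H^i(\Lambda)$ is finitely generated over $\Lambda$, and there are exact sequences
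\begin{equation}\label{control}
0\to M^i/\p_r^k\to H^i(\Lambda/\p_r^k)\to M^{i+1}[\p_r^k]\to0.
\end{equation}
Projection to the $N_Q$-coinvariants identifies $eH^i(Y_{1,\overline\Q},\cE_r(2))$ with $H^i(\Lambda/\p_r)[1/p]$. For $r=0$, the operator $U$ corresponds to $p^{k_1+k_2-6}$ times the usual double coset operator. The same statements hold with compact supports.

\subsubsection{The exterior square Galois representation}
Every system of eigenvalues of $\TT$ in the interior cohomology of $\cE_r$ comes from the discrete spectrum of $\G$, and so has an Arthur parameter $\phi$. Suppose that $r>0$ and $\phi$ is generic, or that $r=0$ and $\phi=(\tau\otimes\chi_E)\boxplus1$. The cuspidal constituents of $\phi$ are then self-dual and, up to twist, regular algebraic. By \cite{CH}, there is a self-dual six-dimensional representation $\rho_\phi$ of $G_\Q$, unramified outside $\Sigma$, with $\det(1-X\rho_\phi(\Fr_\ell))=P_\ell(X)$. It is de Rham at $p$, with Hodge--Tate weights
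\begin{equation}\label{HT}
\pm(k_1-1+r),\quad\pm(k_2-2+r),\quad\pm r.
\end{equation}

\begin{theorem}[{\cite{Art}, \cite[Chapter 9]{Zhu}}]\label{AZ}
Every irreducible constituent of the $\phi$-part of the interior cohomology $H^4_!(Y_\G(K)_{\overline\Q},\cE_r(2))$ occurs in $\rho_\phi$. If $\phi=(\tau\otimes\chi_E)\boxplus1$, the $\phi$-part of the intersection cohomology is concentrated in degree $4$. It equals $\bigoplus\pi_f^K\otimes W(\pi_f)$, where the $\pi_f$ are pairwise non-isomorphic and each $W(\pi_f)$ has semisimplification $V\oplus\mathbf 1$.
\end{theorem}

The cited results hold up to the outer automorphism of $\G$. This does not affect the statement: $\TT$ is fixed by that automorphism, and in the second case so is every $\pi_v$, as its parameter contains the trivial character.

\section{The two variable Euler system}\label{sec:ES}

\subsection{Global classes and norm relations}

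Let ${}_c\theta$ be Kato's theta function on the universal elliptic curve \cite[\S1]{Kat}. Its values at torsion points give an additive map $\varphi\mapsto{}_cg_\varphi$ to the units of the modular tower. It is defined on integer-valued Schwartz functions on $\A_f^2$ which vanish at $0$ and are spherical at the primes dividing $c$. It is equivariant for the elements of $\GL_2(\A_f)$ which lie in $\GL_2(\Z_\ell)$ at those primes (see \cite[\S7]{LSZ}). We pull these units back to $Y_\HH$ by the first projection, write $\kappa$ for the Kummer map, and extend $\Z_p$-linearly. Let $\varphi_n$ be the characteristic function of $((1,1)+p^n\Z_p^2)\times\prod_{\ell\in\Sigma-\{p\}}\Z_\ell^2$.

The Weil pairing maps the tower $Y_\HH$ to $\mathrm{Spec}\,\Q^{\mathrm{ab}}$. We let $\A_f^\times$ act on the target by the Artin map, normalized so that this morphism is equivariant for $\det$. For $\ell\notin\Sigma$, let $q_\ell$ be the $p$-part of $\ell-1$ and let $D_\ell\subset\Z_\ell^\times$ be the subgroup of index $q_\ell$. For $m$ as in Theorem \ref{main1}, put $D_{(m)}=\prod_{\ell\mid m}D_\ell\prod_{\ell\nmid m}\Z_\ell^\times$ and
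\[\Omega_{(m)}=(\A_f^\Sigma)^2\times\G(\A_f^\Sigma)/K^\Sigma\times(\A_f^\Sigma)^\times/D_{(m)}.\]
The group $\HH(\A_f^\Sigma)$ acts on the three factors through $h_1$, $\iota$, and $\det$. A \emph{test function} is an invariant locally constant map $f:\Omega_{(m)}\to\Z_p$ with compact support modulo this group.

A point $y$ of the last two factors has a compact open stabilizer $C_y$. Translation by $y$ gives a finite morphism
\[\iota_y:Y_\HH(C_yC_\Sigma\HH(p^n))\longrightarrow Y_n\times\mathrm{Spec}\,\Q(m)(\mu_{p^n}).\]
Fix an $\HH$-invariant vector $w$ in the lattice of $\cE_0$, with image $\overline w$ in $S$. Let $\zeta_n$ be the tautological root of unity of order $p^n$. For a finite quotient $R$ of $\Lambda$ and large $n$, define
\[z_n(f)=\sum_y\iota_{y*}\big(\kappa({}_cg_{f(\cdot,y)\otimes\varphi_n})\otimes\overline w\big)\otimes\zeta_n^{\otimes-1}\in H^5(Y_{n,\Q(m)(\mu_{p^n})},\cS_R(2)),\]
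where $y$ runs over representatives of the orbits. This is the formalism of \cite{LSZ}. Functoriality of push-forward and base change along the \'etale covers in the tower give two properties. Corestriction from $\Q(m\ell)$ to $\Q(m)$ corresponds to summing $f$ over $\Z_\ell^\times/D_\ell$. Hecke operators of $\G\times\G_m$ at $\ell\nmid m$ correspond to Hecke operators on $f$.

Let $f_\ell^0$ be the characteristic function of the $\HH(\Q_\ell)$-orbit of $\Z_\ell^2\times\{(1,1)\}$, and let $f'_\ell$ be the function of Corollary \ref{lift} below. Put $f_m=\prod_{\ell\mid m}f'_\ell\prod_{\ell\nmid m}f_\ell^0$.

\begin{theorem}\label{ES}
For $F=\Q(m)\Q_j$, the classes $e\cdot\cor_{\Q(m)(\mu_{p^n})/F}\,z_n(f_m)$ define $z_F\in H^1(F,M^4)$. These are compatible in $j$, and $\cor_{F\Q(\ell)/F}\,z_{F\Q(\ell)}=P_\ell(\ell^{-1}\Fr_\ell^{-1})z_F$ for $\ell\nmid m$.
\end{theorem}

\begin{proof}
By Lemma \ref{wild}, the classes are independent of large $n$. They are then compatible in $j$ and in $R$. Their images in $H^0(F,H^5(R))$ are norms from every layer of a $\Z_p$-extension, and vanish because $H^5(R)$ is a finite $p$-group. The Hochschild--Serre spectral sequence thus gives classes in $H^1(F,H^4(R))$, and we pass to the limit over $R$. The last relation follows from Corollary \ref{lift}.
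\end{proof}

\subsection{The computation at $p$}
We use the open orbit method of \cite{Loe}, with pull-backs in place of traces.

\begin{lemma}\label{wild}
For large $n$, the pull-back of $\cor_{/F}\,z_n(f)$ to $Y_{n+1}$ is $\cor_{/F}\,z_{n+1}(f)$.
\end{lemma}

\begin{proof}
By Shapiro's lemma, we may replace $F$ by $\Q(m)$ and $R$ by $R[\Gal(\Q_j/\Q)]$. Fix $y$ and write $g_n={}_cg_{f(\cdot,y)\otimes\varphi_n}$. The term indexed by $y$ is the push-forward, from level $C_n$, of
\[s_n=\cor_{\HH(p^n)}^{C_n}\big(\kappa(g_n)\otimes\overline w\otimes\zeta_n^{\otimes-1}\big).\]
By Lemma \ref{orbit}, the square formed by the levels $C_{n+1},C_n,K_{n+1},K_n$ is Cartesian. So it is enough to show that $s_n$ restricts to $s_{n+1}$.

We have $C_n=C_{n+1}\HH(p^n)$. By Mackey's formula, the restriction of $s_n$ is the corestriction of the same class from $C'=C_{n+1}\cap\HH(p^n)$. The group $C'/\HH(p^{n+1})$ permutes simply transitively the $p^2$ cosets of $p^{n+1}\Z_p^2$ in $(1,1)+p^n\Z_p^2$. Hence $g_n$ is the norm of $g_{n+1}$ under this group. The other factors are invariant under $C'$, and the lemma follows.
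\end{proof}

\subsection{Unramified computations}
Fix $\ell\notin\Sigma$ with $\ell\equiv1\bmod p$. The local factor of $\Omega_{(1)}$ is the set $\Omega$ of triples $\omega=(v,\cL,i)$, where $v\in\Q_\ell^2$, $\cL$ is a self-dual lattice in $\VV\otimes\Q_\ell$, and $i\in\Z$. Let $X$ act on functions by translating $i$. As in \cite{CFL}, the norm relation reduces to a divisibility for the values of $P_\ell(X)f$. We prove it by restriction to fixed points, following the Brauer homomorphism of \cite{TV}.

Say that $\omega$ is \emph{toric} if there is a cocharacter $\nu$ of $\HH_{/\Q_\ell}$ with the following properties: $\det\nu(a)=a$; the weights of $\iota\nu$ on $\VV$ are $(1,0,0,0,0,-1)$; $\nu(\Q_\ell^\times)$ fixes $v$; and $\nu(\Z_\ell^\times)$ fixes $\cL$.

\begin{lemma}\label{toric}
If $f:\Omega\to\Z_p$ is invariant and $\omega$ is toric, then $(P_\ell(X)f)(\omega)\equiv0\bmod q_\ell$.
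\end{lemma}

\begin{proof}
Let $K$ be the stabilizer of $\cL$. Let $M=\GL_1\times\SO_4$ be the centralizer of $\iota\nu$, and let $N'$ be the unipotent radical of a parabolic with Levi $M$. A lattice fixed by a non-trivial element of $\nu(\mu_{q_\ell})$ is the sum of its intersections with the three weight spaces, since the three eigenvalues are distinct modulo $\ell$. It therefore lies in $M\cL$. So $\nu(\mu_{q_\ell})$ acts on each set $N'g\cL$, with $g\in M$, freely away from the point $g\cL$.

Let $\mathcal T$ be a spherical Hecke function. Modulo $q_\ell$ we obtain
\[\sum_{g\in\G(\Q_\ell)/K}\mathcal T(g)f(v,g\cL,i)\equiv\sum_{g\in M/M\cap K}\mathcal T(g)f(v,g\cL,i),\qquad
\mathcal T(g)\equiv\sum_{g'\in N'gK/K}\mathcal T(g').\]
The last sum is the Satake transform of $\mathcal T$ to $M$, up to an integral power of $\ell\equiv1$. The transform of $P_\ell(X)$ is divisible by $(1-YX)(1-Y^{-1}X)$, where $Y$ is translation by the central element $\iota\nu(\ell)$ of $M$. One of these factors kills the function $(g,i)\mapsto f(v,g\cL,i)$ on $M\times\Z$, because $f$ is invariant under $\nu(\ell)$.
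\end{proof}

\begin{proposition}\label{cong}
Let $f:\Omega\to\Z_p$ be invariant. If the stabilizer of $\omega$ contains an element with determinant outside $D_\ell$, then $(P_\ell(X)f)(\omega)\equiv0\bmod q_\ell$.
\end{proposition}

\begin{proof}
Suppose first that $v\neq0$. The stabilizer is a compact $\ell$-adic group, so it contains an element $s=(s_1,s_2)$ of $p$-power order with $d=\det s\neq1$. As $p$ is odd and $\ell\equiv1\bmod p$, the eigenvalues of $s_1,s_2$ lie in $\Q_\ell$. In suitable bases, $s_1=\diag(1,d)$ with $v$ on the fixed line, and $s_2=\diag(b,b')$ with $bb'=d$. The eigenvalues of $\iota(s)$ on $e_{11},e_{22},e_{12},e_{21},\VV_T$ are $b^{-1},b,b'^{-1},b',1$. The lattice $\cL$ is the sum of its intersections with the eigenspaces.

We claim that $\omega$ is toric for $\nu(a)=(\diag(1,a),\diag(a,1))$, which moves only $e_{11}$ and $e_{22}$. If $b\neq b'$, we may assume $b\neq1$. Then $b^{\pm1}$ are simple eigenvalues, and the claim follows. If $b=b'$, the eigenspaces are $\VV_T$ and the two rows of $M_2$. Since $s_2$ is scalar, we may choose the second basis so that $\cL$ meets the first row in the span of $e_{11},e_{12}$. It then meets the second row in the dual lattice, and the claim follows again. Lemma \ref{toric} applies in both cases.

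Suppose that $v=0$ and $\ell$ splits in $E$. The reduction of $\cL\cap(\VV_0\otimes\Q_\ell)$ is the orthogonal of a plane in a split six-dimensional space over $\F_\ell$. Its non-degenerate quotient either has dimension at least $3$ or is a split plane. By Hensel's lemma, $\cL\cap(\VV_0\otimes\Q_\ell)$ contains a unimodular hyperbolic plane. By Witt's theorem, this plane is conjugate under $\HH(\Q_\ell)$ to the span of $e_{11},e_{22}$. So $\omega$ is toric.

Finally, suppose that $v=0$ and $\ell$ is inert. Invariance under the scalar $(\ell,\ell)$ shows that $1-X^2$ kills $f(0,\cdot,\cdot)$, and $1-X^2$ divides $P_\ell(X)$.
\end{proof}

On the classes $z_n(f)$, the operator $X$ acts as $\Fr_\ell^{\pm1}$ times a power of $\ell$, which comes from the twist by $\zeta_n^{\otimes-1}$. By the symmetries noted in \S\ref{sec:P}, the operator $P_\ell(\ell^{-1}\Fr_\ell^{-1})$ is therefore induced by an element $\mathcal P_\ell$ of the ideal $(P_\ell(X),q_\ell)$ of the Hecke algebra of $\G\times\G_m$. Let $\Omega'\to\Omega$ be the covering obtained by replacing $\Z_\ell^\times$ with $D_\ell$. Its group is $\Delta=\Z_\ell^\times/D_\ell$.

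\begin{corollary}\label{lift}
There is a test function $f'_\ell$ on $\Omega'$ whose sum over $\Delta$ is $\mathcal P_\ell f_\ell^0$.
\end{corollary}

\begin{proof}
Put $f=\mathcal P_\ell f^0_\ell$. Over the open and closed set where $q_\ell$ divides $f$, take $f'_\ell=f/q_\ell$. The preimage of the complement in $\HH(\Q_\ell)\backslash\Omega'$ is a profinite set, on which $\Delta$ acts freely by Proposition \ref{cong}. There, take $f$ times the characteristic function of an open and closed fundamental domain.
\end{proof}

\section{The Eisenstein pole and the degree 5 representation of $\GSp_4$}

\subsection{A first-term identity for Siegel units}
Put $l(a)=(1-1/p)\log_pa$. This is a surjection $\Z_p^\times\to\Z_p$, and $l(c)$ is a unit. Writing $q=p^n$, we have
\begin{equation}\label{fermat}
(a^{q-q/p}-1)/q\equiv l(a)\bmod q.
\end{equation}
Let $Y(q)$ be the modular curve over $\Q$ of full level $q$, with universal basis $(P_1,P_2)$ and Weil pairing $\zeta$. Let $Y^{\mathrm{sp}}$ be its stack quotient by the diagonal torus of $\GL_2(\Z/q)$, and put
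\[s=\cor\big(\kappa({}_c\theta(P_1+P_2))\otimes\zeta^{\otimes-1}\big)\in H^1(Y^{\mathrm{sp}},\Z/q).\]
The full modular tower is connected, as a scheme over $\Q$. It is a Galois covering of $Y^{\mathrm{sp}}$ whose group $\Gamma\subset\GL_2(\widehat\Z)$ consists of the matrices which are diagonal modulo $q$. For an element of $\Gamma$, let $a,d$ be the diagonal entries of its $p$-component. They are multiplicative modulo $q^2$, so $l(a/d)$ is a character $\Gamma\to\Z/q$.

\begin{proposition}\label{shimura}
We have $s=\pm c^2\,l(c)\cdot l(a/d)$.
\end{proposition}

\begin{proof}
On the full tower, $s\otimes\zeta$ becomes the Kummer class of
\[\prod_{u,v\in(\Z/q)^\times}{}_c\theta(uP_1+vP_2)^{(uv)^{-1}}.\]
Up to roots of unity, ${}_c\theta(uP_1+vP_2)=g_{u,v}^{c^2}/g_{cu,cv}$, where $g_{u,v}$ is the classical Siegel function, a unit on the tower. The exponent of each $g_{u,v}$ in the product is $c^2(uv)^{-1}-c^2(uv)^{-1}=0$ modulo $q$. So the product is a $q$-th power, and $s$ is a character of $\Gamma$.

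Exchanging $P_1$ and $P_2$ fixes the unit and inverts $\zeta$. Hence conjugation by $\left(\begin{smallmatrix}&1\\1&\end{smallmatrix}\right)\in\GL_2(\Z_p)$ sends $s$ to $-s$, and $s$ is trivial on the prime-to-$p$ part of $\Gamma$. It is also trivial on the two unipotent subgroups at $p$, which are inverted by $\diag(-1,1)$. It follows that $s=B\cdot l(a/d)$ for a constant $B$.

To find $B$, restrict to the Tate curve over $\bigcup_k\Q((\mathbf q^{1/k}))$. This field has absolute Galois group $G_\Q$, and $l(a/d)$ restricts to $\pm l(\cyc)$. The points of $Y(q)$ above it are the pairs $(\mathbf q^{u/q},\zeta_0)$, with $0<u<q$ prime to $p$ and $\zeta_0$ a primitive $q$-th root of unity. By \cite[\S1]{Kat},
\[{}_c\theta(y)=\mathbf q^{(c^2-1)/12}(-y)^{(c-c^2)/2}\gamma(y)^{c^2}\gamma(y^c)^{-1},\qquad
\gamma(y)=\prod_{k\geq0}(1-\mathbf q^ky)\prod_{k\geq1}(1-\mathbf q^ky^{-1}).\]
At $y=\mathbf q^{u/q}\zeta_0$, the leading coefficient is $\pm\zeta_0^{(c-c^2)/2+c\lfloor cu/q\rfloor}$, and it determines the Kummer class. Since $\sum u^{-1}\equiv0$, the restriction of $s$ is
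\[\pm\Big(\sum_uu^{-1}c\lfloor cu/q\rfloor\Big)\cdot\cor_{\Q(\mu_q)/\Q}\big(\kappa(\zeta_0)\otimes\zeta_0^{\otimes-1}\big).\]
Expand $\prod_u(cu-q\lfloor cu/q\rfloor)=\prod_uu$ modulo $q^2$. This gives Lerch's congruence $\sum_u(cu)^{-1}\lfloor cu/q\rfloor\equiv l(c)$, so the first factor is $c^2l(c)$. The class $\kappa(\zeta_0)\otimes\zeta_0^{\otimes-1}$ is the character $(\cyc-1)/q$. Its corestriction is its composite with the transfer, which is $l(\cyc)$ by \eqref{fermat}. Hence $B=\pm c^2l(c)$.
\end{proof}

\subsection{Special cycles and a theta correspondence}\label{sec:theta}
Let $\m$ be the maximal ideal of $\TT\otimes\overline\Q_p$ attached to $(\tau\otimes\chi_E)\boxplus1$. Let
\[Z\in H^4(Y_{1,\overline\Q},\cE_0(2))^{G_\Q}\]
be the push-forward of $w$ from $Y_\HH(\HH(\widehat\Z^\Sigma)C_\Sigma C_1)$.

\begin{proposition}\label{cycle}
One can choose $\Sigma$, $K_\Sigma$, and $w$ so that the $\m$-component of $eZ$ is non-zero.
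\end{proposition}

The proof needs two lemmas. Let $\mathbf m(g)$, for $g\in\GL_2(\Q_p)$, denote the elements of the Siegel Levi of $\Sp_4(\Q_p)$. For a holomorphic form $f$ of weight $(k_1,k_2)$ in $\sigma|_{\Sp_4}$, let $a(f)$ be its $T$-th Fourier coefficient, and put
\[a_n(f)=p^{n(k_1+k_2)}a(\mathbf m(p)^nf),\qquad u=p^{k_1+k_2-3}\alpha_1^2.\]
For large $n$, $a_n(f)$ depends only on the image of $f$ in the Siegel Jacquet module at $p$. On the four graded pieces of the Jacquet module of the principal series, $\mathbf m(p)$ acts by $p^{-3}\alpha_i^2$. By (H2), $\alpha_i^2\neq\alpha_1^2$ for $i\neq1$. So $a_n(f)$ is eventually an exponential polynomial in $n$, with a term $a^{\mathrm{ord}}(f)u^n$ which depends only on the component of $f$ in the first piece. All $\alpha_i$ have complex absolute value $1$ \cite{Wei}.

Finally put $\mathcal H=1-p^{-3}\sum_D\mathbf m(D^{-1})+p^{-5}\mathbf m(p^{-1})$, where $D$ runs over $\GL_2(\Z_p)\backslash\GL_2(\Z_p)\diag(p,1)\GL_2(\Z_p)$.

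\begin{lemma}\label{ordcoef}
There are an irreducible constituent $\sigma_0$ of $\sigma|_{\Sp_4}$ and a holomorphic form $f$ in $\sigma_0$, fixed by $\Sp_4(\Z_p)$, with $a^{\mathrm{ord}}(\mathcal Hf)\neq0$.
\end{lemma}

\begin{proof}
By (H1), $\Phi$ has a non-zero Bessel period $B(\Phi)$ for $T$ and some unitary character $\xi$ of $\A_E^\times/E^\times\A^\times$ unramified at $p$. The formula of Andrianov and Sugano \cite{Sug} reads
\[\sum_{n\geq0}B(\diag(p^n,p^n,1,1)\Phi)X^n=B(\Phi)\,\frac{\prod_{\p\mid p}(1-\xi(\p)p^{-2}X)}{\prod_i(1-\alpha_ip^{-3/2}X)}.\]
The numerator does not vanish at $X=p^{3/2}\alpha_1^{-1}$. Hence $B(\mathbf m(p)^n\Phi)$ has a non-zero term in $(p^{-3}\alpha_1^2)^n$. This Bessel period is a linear combination, independent of $n$, of $T$-th coefficients of prime-to-$p$ translates of $\mathbf m(p)^n\Phi$. So one of these translates of $\Phi$ has a component $f$, in some $\sigma_0$, with $a^{\mathrm{ord}}(f)\neq0$.

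The first piece of the Jacquet module is $|\det|^{3/2}$ times a unitary unramified principal series of $\GL_2(\Q_p)$. On its spherical vector, $\mathcal H$ acts by $(1-b_1/p)(1-b_2/p)$ with $|b_1|=|b_2|=1$. This scalar is not zero.
\end{proof}

For a Schwartz function $\varphi$ on $\VV(\A_f)^2$, let $\theta(\varphi)$ be the theta series of Kudla--Millson and Funke--Millson. It is a closed $\cE_0$-valued $4$-form on $Y_\G$. Let $\eta$ be a closed, rapidly decreasing $\cE_0$-valued $4$-form. By \cite[Theorems 1.1 and 1.2]{FM}, $\Theta_\varphi=\int\theta(\varphi)\wedge\eta$ is a holomorphic Siegel modular form of weight $(k_1,k_2)$, and
\begin{equation}\label{KM}
a(\Theta_\varphi)=\langle Z(\varphi),\eta\rangle,\qquad Z(\varphi)=\sum_{g\in\SO(\VV_0)(\A_f)\backslash\G(\A_f)/K}\varphi(g^{-1}x)\,Z(x,g).
\end{equation}
Here $Z(x,g)$ is the translate by $g$ of the Shimura surface of $\SO(\VV_0)$. The components of the vector $a(\Theta_\varphi)$ correspond to $\HH$-invariant coefficients $w$ on this surface. The map $\varphi\mapsto Z(\varphi)$ is $\G(\A_f)$-equivariant, and $\varphi\mapsto\Theta_\varphi$ is $\Sp_4(\A_f)$-equivariant. Let $\varphi^0$ be the characteristic function of $\LL_p^2$.

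\begin{lemma}\label{theta}
There is such a form $\eta$, fixed by $\G(\Z_p)$ and with Hecke eigenvalues $\m$, for which the form $f$ of Lemma \ref{ordcoef} equals $\Theta_{\varphi^p\otimes\varphi^0}$ for some $\varphi^p$.
\end{lemma}

\begin{proof}
We first recall why the theta lift $\pi$ of $\sigma_0$ to $\mathrm O(\VV)$ is non-zero (\textit{cf}. \cite{Li}). Use the mixed model attached to a rational isotropic plane of $\VV_0$. Take the Fourier coefficient of the lift of $f'\in\sigma_0$ along the unipotent radical of the stabilizer of this plane, for the character given by $x$. It unfolds to
\[\int_{N_{\mathrm{Sieg}}(\A)\backslash\Sp_4(\A)}\overline{f'_T(g)}\,\varphi_1(y_0g)\,(\omega_T(g)\varphi_2)(x)\,dg,\]
where $y_0$ is a basis of the standard Lagrangian, $f'_T$ is the $T$-th Fourier coefficient, and $\omega_T$ is the Weil representation for $\VV_T$. At unramified places, the integrand is supported on $N_{\mathrm{Sieg}}\Sp_4(\Z_\ell)$. At the remaining places, $\varphi_1$ can localize $g$ near any point. Since $f'_T\neq0$ for some $f'$, we get $\pi\neq0$.

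Automorphic representations of $\SO(3,1)$ transfer to $\GL_4$, while $\tau$ is cuspidal. So $\sigma_0$ does not lift to $\mathrm O(3,1)$, and $\pi$ is cuspidal by the tower property. By \cite{Moe}, $\pi$ is irreducible and lifts back to $\sigma_0$. Its twists by non-trivial sign characters lift to zero on $\Sp_4$, by the conservation relation \cite{SZ}. We may therefore integrate over $\G$ instead of $\mathrm O(\VV)$. The unramified correspondence shows that $\pi$ has eigenvalues $\m$, and that $\varphi^0$ has non-zero image in $\sigma_{0,p}\otimes\pi_p$.

At infinity, the lowest $K$-type of $\sigma_0$ has minimal degree in the Fock model. Its joint harmonics have highest weight vector $\Delta_1^{k_1-k_2}\Delta_2^{k_2-1}$, where the $\Delta_i$ are the leading minors in isotropic coordinates on the positive $4$-plane. By \cite[Lemma 4.1]{How}, this vector has non-zero image in $\sigma_{0,\infty}\otimes\pi_\infty$. It is a component of the Schwartz form of \cite{FM}: the Kudla--Millson factor contributes $\Delta_2^2$, and the coefficient contributes the rest.

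Hence, for suitable $\varphi=\varphi^p\otimes\varphi^0$ and holomorphic $f'\in\sigma_0$, the Petersson product $\eta'=(\theta(\varphi),f')$ is a non-zero cuspidal differential form. It is harmonic by Kuga's lemma. Take $\eta=*\overline{\eta'}$, so that $(\Theta_\varphi,f')=\|\eta'\|^2\neq0$. The forms $\Theta_{\varphi^p\otimes\varphi^0}$ thus give a non-zero submodule of the irreducible $\Sp_4(\A_f^p)$-module of holomorphic forms in $\sigma_0$ fixed by $\Sp_4(\Z_p)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cycle}]
Take $\eta$ and $\varphi^p$ from Lemma \ref{theta}, and choose $\Sigma$ and $K_\Sigma$ so that both have level $K^\Sigma K_\Sigma$. Let $\varphi^{\mathrm{op}}$ be the characteristic function of the pairs $y\in\LL_p^2$ which pair perfectly with $N$. Let $\varphi^{\mathrm{pr}}$ be that of the pairs which are independent modulo $p$.

The group $N_Q(\Z_p)$ acts simply transitively on the pairs $y\in\LL_p^2$ with a given invertible $\overline N$-component and a given Gram matrix. If this matrix is divisible by $p^2$, those lying in $p\varpi\LL_p^2$ form one orbit of $\varpi N_Q(\Z_p)\varpi^{-1}$. Therefore $([K_1\varpi K_1]\varphi^{\mathrm{op}})(y)=\varphi^{\mathrm{op}}(py)$ whenever $y$ has integral Gram matrix.

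An isotropic plane modulo $p$ is opposite to $p^5$ isotropic planes. So, for $n\geq1$ and on pairs with Gram matrix $T$, the trace of $\varphi^{\mathrm{op}}(p^n\,\cdot\,)$ to $\G(\Z_p)$ is $p^5\varphi^{\mathrm{pr}}(p^n\,\cdot\,)$. In the Weil representation, $(\mathbf m(g)\varphi)(y)=|\det g|^3\varphi(yg)$. Inclusion and exclusion over the kernel of $y$ modulo $p$ then gives $\varphi^{\mathrm{pr}}=\mathcal H\varphi^0$. Combining these facts with \eqref{KM} and the normalization of $U$, we find
\[\langle U^nZ(\varphi^p\otimes\varphi^{\mathrm{op}}),\eta\rangle=C\cdot a_n(\mathcal Hf)\qquad(n\geq1),\]
with $C\neq0$ independent of $n$. By Lemma \ref{ordcoef}, the right side has a non-zero term in $u^n$, and $u$ is a $p$-adic unit. So the $\m$-component of $eZ(\varphi^p\otimes\varphi^{\mathrm{op}})$ is non-zero for some $w$.

By Witt's theorem, the double cosets contributing to this cycle have representatives $g$ supported on $\Sigma-\{p\}$. For one of them, $eZ(x,g)$ has non-zero $\m$-component. After replacing $K_\Sigma$ with $gK_\Sigma g^{-1}$, this class becomes a non-zero multiple of $eZ$.
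\end{proof}

\subsection{The Hida family through the theta lift}
Fix data as in Proposition \ref{cycle}, and let $L$ be large enough.

\begin{proposition}\label{family}
Over a small disc there is a direct summand $\W$ of $M^4\otimes_\Lambda\cA$, free of rank $6$ and stable under $G_\Q$ and $\TT$, with the following properties.
\begin{enumerate}
\item The image $t$ of $eZ$ in $W_0$ is non-zero, and $W_0=V\oplus Lt$.
\item For almost all classical $r$, $W_r$ is an absolutely irreducible $\rho_\phi$, with weights \eqref{HT}.
\item $\TT$ acts by scalars, $P_\ell(X)=\det(1-X\Fr_\ell\mid\W)$, and $\mathrm{tr}(g\mid\W)=\mathrm{tr}(g^{-1}\mid\W)$ for $g\in G_\Q$.
\end{enumerate}
\end{proposition}

\begin{proof}
The eigenvalues in boundary and Eisenstein cohomology come from automorphic representations of $\GL_1\times\SO(3,1)$ or $\GL_2\times\SO(2)$ \cite{Fra}. Their transfers to $\GL_6$ have no cuspidal constituent of rank $5$. By strong multiplicity one, the $\m$-parts of cohomology with and without supports coincide and are cuspidal. So Theorem \ref{AZ} describes them.

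Let $\mathcal O$ be the ring of germs of analytic functions at $r=0$, a Henselian discrete valuation ring. The $\m$-part of $M^i\otimes\mathcal O$ is a direct summand. By \eqref{control} and Nakayama's lemma, it vanishes for $i\neq4$. For $i=4$ it is free, with special fibre
\[\bigoplus_{\pi_f}(\pi_f^p)^{K^\Sigma K_\Sigma}\otimes e\pi_p^{K_1}\otimes W(\pi_f).\]
The parameter of $\pi_p$ is $(t_1,t_2,t_3)=(\alpha_1\alpha_2,\alpha_1\alpha_3,1)$. On the $K_1$-invariants of the corresponding principal series, the eigenvalues of $U$ are $p^{k_1+k_2-3}t_i^{\pm1}t_j^{\pm1}$ with $i<j$. By (H2), exactly one of them is a unit. So only one $\pi_p$ contributes, and $\dim e\pi_p^{K_1}=1$.

There is thus a primitive idempotent in the image of the prime-to-$p$ Hecke algebra which cuts out one $W(\pi_f)$ and does not kill $eZ$. Lift it over $\mathcal O$ and spread it out to a disc. Its image is $\W$.

The $\m$-part of $H^4(Y_1)$ is primitive, since $H^6_\m=0$. By the Hodge--Riemann relations, the Poincar\'e pairing is non-degenerate on the span of the $\m$-components of the special cycles. This span contains $t$ and is fixed by $G_\Q$. So $Lt$ has a stable complement in $W_0$, which proves (1).

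The same construction applies with compact supports. After shrinking the disc, $W_r$ therefore lies in the interior cohomology for classical $r$. We may also assume that, for one $\ell$, the resultant of $P_\ell(X)$ and $P_\ell(\ell X)$ is invertible on $\W$, as it is on $W_0$. All Arthur parameters occurring in $W_r$ are then generic.

Let $s_8$ be the standard polynomial, which vanishes on $4\times4$ matrices and not on $5\times5$ matrices. For suitable $y_i\in L[G_\Q]$, the trace of $y_0s_8(y_1,\dots,y_8)$ on $\W$ is non-zero at $r=0$, hence at almost all $r$. For such $r$, $W_r$ has an absolutely irreducible constituent of dimension at least $5$. If $r>0$ is classical, this constituent occurs in some $\rho_\phi$ by Theorem \ref{AZ}. Were its dimension $5$, the remaining character of $\rho_\phi$ would be self-dual, and so of weight $0$. This contradicts \eqref{HT}, and (2) follows. The assertions of (3) hold at these infinitely many points, hence on the disc.
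\end{proof}

Theorem \ref{main1} follows by projecting the classes of Theorem \ref{ES} to $\W$.

\subsection{The reciprocity law}\label{sec:rec}

\begin{proof}[Proof of Theorem \ref{main2}]
\emph{The formula.} Identify $\Lambda/\p_0^2$ with the dual numbers $\Z_p[\varepsilon]$ by $[a]\mapsto1+\varepsilon\,l(a)$. Let $R=\Z/p^k$ and $n>k$, and let $\delta$ be the connecting map of
\[0\to\cS_R\xrightarrow{\ \varepsilon\ }\cS_{R[\varepsilon]}\to\cS_R\to0\]
in \'etale cohomology over $\Q$. Let $\iota_n:Y_\HH(\HH(\widehat\Z^\Sigma)C_\Sigma C_n)\to Y_n$ be the natural map. By Lemma \ref{orbit}, $\iota_{n*}\overline w$ is the image of $Z$, and $C_n$ acts on $\overline w\otimes1\in\cS_{R[\varepsilon]}$ by $1-\varepsilon\,l(a/d)$. Push-forward commutes with connecting maps, so
\[\delta(\iota_{n*}\overline w)=\pm\iota_{n*}\big(l(a/d)\otimes\overline w\big).\]
On the other hand, the covering of level $\HH(p^n)$ over level $C_n$ is the pull-back of $Y(p^n)\to Y^{\mathrm{sp}}$. By Proposition \ref{shimura},
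\[\cor_{/\Q}\,z_n(f_1)=\iota_{n*}(s\otimes\overline w)=\pm c^2l(c)\,\delta(\iota_{n*}\overline w)\quad\text{in }H^5(Y_{n,\Q},\cS_R(2)).\]

Now apply $e$. The left side vanishes over $\overline\Q$, as in the proof of Theorem \ref{ES}. Hence $eZ$ lifts to some $\widetilde Z\in H^4(R[\varepsilon])$. Connecting maps are compatible with the Hochschild--Serre spectral sequence \cite[Lemma 9.5]{Jan}. So the image of $e\,\delta(\iota_{n*}\overline w)$ in $H^1(\Q,\varepsilon H^4(R))$ is, up to sign, the class of $g\mapsto g\widetilde Z-\widetilde Z$. Pass to the limit over $k$, and project to $\W/r^2\W$ using \eqref{control}. Since $[a]$ maps to $a^r$, we have $r=(1-1/p)\varepsilon$, and the formula follows.

\emph{The component along $t$.} Lift a basis of $V\oplus Lt$ to $\W/r^2\W$. The off-diagonal blocks of the Galois action are divisible by $r$. So the diagonal blocks $A$ and $\xi$, of sizes $5$ and $1$, are representations. Let $*$ be the anti-involution $g\mapsto g^{-1}$ of $L[G_\Q]$. Choose $y\in L[G_\Q]$ acting by $0$ on $V$ and by $1$ on $t$. As $V$ is self-dual, $y^*$ has the same property. Then $A(y^2)=A(y^{*2})=0$, and Proposition \ref{family}(3) gives
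\[\xi(y)^2\xi(g)=\mathrm{tr}(y^2g)=\mathrm{tr}(g^{-1}y^{*2})=\xi(y^*)^2\xi(g)^{-1}.\]
Comparing with $g=1$, we get $\xi^2=1$, and so $\xi=1$. The component of $\beta(t)$ along $t$ is $(\xi-1)/r=0$.

\emph{Non-vanishing.} Let $\Theta$ be the Sen operator of $\W$, acting on its Sen module $\mathbf D$ (\cite{Sen}, \cite{BC}). By Proposition \ref{family}(2) and density, its characteristic polynomial has the roots \eqref{HT}. Near $r=0$, the roots $\pm r$ define a direct summand $\mathbf D'$ of rank $2$, on which $\Theta^2=r^2$. Since $W_0$ is Hodge--Tate, $\Theta$ vanishes on $\mathbf D'/r\mathbf D'$. Thus $\Theta=rJ$ on $\mathbf D'$, with $J^2=1$.

The invariant vector $t$ lies in $\mathbf D'/r\mathbf D'$. The extension with class $\beta(t)$ is the preimage of $Lt$ in $\W/r^2\W$. Its Sen operator sends a lift of $t$ in $\mathbf D'/r^2\mathbf D'$ to $rJt\neq0$. Hence the image of $\beta(t)$ in $H^1(\Q_p,W_0\otimes\C_p)$ is $\pm Jt\cdot\log\cyc\neq0$. By Kato's description of the dual exponential, this image is $\exp^*\beta(t)$ modulo $\mathrm{Fil}^1$, multiplied by $\log\cyc$. So $\exp^*\beta(t)\neq0$.
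\end{proof}

\begin{remark}
The proof gives $\exp^*z_\Q(0)\equiv\pm c^2(1-1/p)^2\log_p(c)\,Jt$ modulo $\mathrm{Fil}^1$. The degree 5 $L$-function enters through $t$. This class is a combination of theta lifts from $\sigma$, and by the Rallis inner product formula \cite{GQT} their norms are $L(1,\sigma,\std\otimes\chi_E)$ times local factors. We do not compute these factors.
\end{remark}

\subsection{Properties of the Euler system}

\begin{proof}[Proof of Corollary \ref{main3}]
(1) The class is non-zero by Theorem \ref{main2}. The module $H^1_{\mathrm{Iw}}(\Q_\infty,V)$ is torsion-free, because $V$ has no invariants under $G_{\Q_\infty}$. It is finitely generated, so the class has non-zero specialization at almost all characters $\chi$ of $\Gal(\Q_\infty/\Q)$.

(2) Take $\chi=\cyc\psi$ with $\psi$ of finite order. Such a $\psi$ is odd, and there are infinitely many. Here $\cE_0$ is trivial, and the twist by $\cyc$ cancels $\zeta_n^{\otimes-1}$. The proof of Lemma \ref{wild} then applies with coefficients $\Z_p[\psi]$, as soon as $p^n$ is divisible by the conductor of $\psi$. So the specialization at $\chi$ is a projection of the \'etale regulator of
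\[\iota_*({}_cg_{\varphi_n})\in\mathrm{CH}^3(Y_{n,\Q(\mu_{p^n})},1),\]
where $\varphi_n$ is extended by the spherical function outside $\Sigma$. It is non-zero for almost all $\psi$, by (1).

(3) Choose $\chi\neq1$ at which the class of (1) is non-zero, and let $z$ be a cocycle for the corresponding class in $H^1(\Q,\W\otimes\chi)$. The representation $W_0\otimes\chi$ has no invariants, and $z(0)$ is not a coboundary. So, for some $g_1,\dots,g_k\in G_\Q$, the matrix with block rows $(g_i-1\mid z(g_i))$ has rank $7$ at $r=0$. It then has rank $7$ at almost all $r$, where $(z_{\Q_j}(r))_j$ is therefore non-zero. As in (1), it is not torsion when $W_r$ is absolutely irreducible.

Suppose that $\rho_\std$ has Zariski dense image. Then so has its restriction to $E(\mu_{p^\infty})$. The argument with $s_8$ and Clifford's theorem show that $W_r$ is irreducible over $\Q_\infty$ for almost all classical $r$. Choose $\gamma\in G_{\Q(\mu_{p^\infty})}$ with $\chi_E(\gamma)=-1$ such that $-1$ is not an eigenvalue of $\rho_\std(\gamma)$. Then $1$ is a simple eigenvalue of $\gamma$ on $W_0$. It remains an eigenvalue on $W_r$, which is self-dual of dimension $6$ with $\det\gamma=-1$, and it is simple for almost all $r$. These are the hypotheses of \cite[Theorems 2.3.2 and 2.3.4]{Rub}, which give the last assertion.
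\end{proof}

\begin{thebibliography}{99}
\bibitem{Art} J. Arthur, \emph{The endoscopic classification of representations: orthogonal and symplectic groups}, AMS Colloq. Publ. 61, 2013.
\bibitem{BC} L. Berger and P. Colmez, Familles de repr\'esentations de de Rham et monodromie $p$-adique, \emph{Ast\'erisque} 319 (2008).
\bibitem{CFL} L. Cai, Y. Fan, and S. Lai, Euler systems and relative Satake isomorphism, arXiv:2410.18392.
\bibitem{Cau} A. Cauchi, Norm-compatible systems of cohomology classes for $\GU(2,2)$, arXiv:1711.10571.
\bibitem{CG} A. Cauchi and A. Gutierrez Terradillos, A two variable Rankin--Selberg integral for $\GU(2,2)$ and the degree 5 $L$-function of $\GSp_4$, arXiv preprint, 2024.
\bibitem{CH} G. Chenevier and M. Harris, Construction of automorphic Galois representations, II, \emph{Camb. J. Math.} 1 (2013).
\bibitem{Fra} J. Franke, Harmonic analysis in weighted $L_2$-spaces, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 31 (1998).
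\bibitem{FM} J. Funke and J. Millson, Cycles with local coefficients for orthogonal groups and vector-valued Siegel modular forms, \emph{Amer. J. Math.} 128 (2006).
\bibitem{GQT} W. T. Gan, Y. Qiu, and S. Takeda, The regularized Siegel--Weil formula (the second term identity) and the Rallis inner product formula, \emph{Invent. Math.} 198 (2014).
\bibitem{Hid} H. Hida, Control theorems of $p$-nearly ordinary cohomology groups for $\mathrm{SL}(n)$, \emph{Bull. Soc. Math. France} 123 (1995).
\bibitem{How} R. Howe, Transcending classical invariant theory, \emph{J. Amer. Math. Soc.} 2 (1989).
\bibitem{Jan} U. Jannsen, \emph{Mixed motives and algebraic $K$-theory}, Lecture Notes in Math. 1400, 1990.
\bibitem{Kat} K. Kato, $p$-adic Hodge theory and values of zeta functions of modular forms, \emph{Ast\'erisque} 295 (2004).
\bibitem{KLZ} G. Kings, D. Loeffler, and S. L. Zerbes, Rankin--Eisenstein classes and explicit reciprocity laws, \emph{Camb. J. Math.} 5 (2017).
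\bibitem{LLZ} A. Lei, D. Loeffler, and S. L. Zerbes, Euler systems for Rankin--Selberg convolutions of modular forms, \emph{Ann. of Math.} 180 (2014).
\bibitem{Li} J.-S. Li, Nonexistence of singular cusp forms, \emph{Compositio Math.} 83 (1992).
\bibitem{Loe} D. Loeffler, Spherical varieties and norm relations in Iwasawa theory, arXiv:1909.09997.
\bibitem{LRZ} D. Loeffler, R. Rockwood, and S. L. Zerbes, Spherical varieties and $p$-adic families of cohomology classes, arXiv:2106.16082.
\bibitem{LSZ} D. Loeffler, C. Skinner, and S. L. Zerbes, Euler systems for $\GSp(4)$, \emph{J. Eur. Math. Soc.} 24 (2022).
\bibitem{LZ1} D. Loeffler and S. L. Zerbes, Iwasawa theory for the symmetric square of a modular form, \emph{J. Reine Angew. Math.} 752 (2019).
\bibitem{LZ2} D. Loeffler and S. L. Zerbes, An Euler system for the adjoint of a modular form, arXiv:2312.04665.
\bibitem{Moe} C. M\oe glin, Non nullit\'e de certains rel\`evements par s\'eries th\^eta, \emph{J. Lie Theory} 7 (1997).
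\bibitem{RR} \'O. Rivero and V. Rotger, Derived Beilinson--Flach elements and the arithmetic of the adjoint of a modular form, arXiv:1806.10022.
\bibitem{Rub} K. Rubin, \emph{Euler systems}, Ann. of Math. Stud. 147, 2000.
\bibitem{Sen} S. Sen, The analytic variation of $p$-adic Hodge structure, \emph{Ann. of Math.} 127 (1988).
\bibitem{Sug} T. Sugano, On holomorphic cusp forms on quaternion unitary groups of degree 2, \emph{J. Fac. Sci. Univ. Tokyo} 31 (1985).
\bibitem{SZ} B. Sun and C.-B. Zhu, Conservation relations for local theta correspondence, \emph{J. Amer. Math. Soc.} 28 (2015).
\bibitem{TU} J. Tilouine and E. Urban, Several-variable $p$-adic families of Siegel--Hilbert cusp eigensystems and their Galois representations, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 32 (1999).
\bibitem{TV} D. Treumann and A. Venkatesh, Functoriality, Smith theory, and the Brauer homomorphism, \emph{Ann. of Math.} 183 (2016).
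\bibitem{Wei} R. Weissauer, Four dimensional Galois representations, \emph{Ast\'erisque} 302 (2005).
\bibitem{Zhu} Y. Zhu, The stabilization of the Frobenius--Hecke traces on the intersection cohomology of orthogonal Shimura varieties, arXiv:1801.09404.
\end{thebibliography}

\end{document}
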